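\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{indentfirst}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\C{\mathbb C}
\newcommand\D{\mathbb D}
\newcommand\B{\mathbb B}
\newcommand\e{{\rm e}}
\newcommand\eps{\varepsilon}
\newcommand\qed{\hfill $\square$\par\medskip}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\MA{\operatorname{MA}}
\newcommand\Capa{\operatorname{Cap}}
\newcommand\cN{\mathcal N}
\newcommand\cM{\mathcal M}
\newcommand\cV{\mathcal V}
\newcommand\cP{\mathcal P}

\title{\bf Approximation numbers of composition operators\\ in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} \emph{We determine the approximation numbers of every composition operator on the Hardy space of the unit ball of $\C^d$, and on the Bergman spaces $A^2_\alpha$, $\alpha\ge0$, of the ball and of the polydisc, up to constant factors in the value and in the index. The number of those which exceed $\eps$ is given by the least Monge--Amp\`ere mass of a plurisubharmonic function lying below an explicit obstacle. The constants do not depend on the symbol, which may touch the boundary, be irregular, or have a pluripolar range. No rate of decay is assumed.}

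\section{Introduction}

The compact composition operators on the Hardy space of the disc were described in 1987 by J.~Shapiro \cite{Sh}, through the Nevanlinna counting function. Those which belong to a Schatten class $S_p$ were described by D.~Luecking \cite{Lue}, and then by Luecking and K.~Zhu \cite{LZ}. In 2008, P.~Lef\`evre, D.~Li, H.~Queff\'elec and L.~Rodr\'{\i}guez-Piazza \cite{LLQR} applied Luecking's criterion to explicit symbols. Their paper closes with a broader problem, suggested by G.~Pisier: to study the approximation numbers $a_n(C_\phi)$ themselves. In this paper we find the size of these numbers for every symbol and in every dimension (Theorem~\ref{an}).
\medskip

On the disc, the problem has been much studied (\cite{LQR1}, \cite{Lens}, \cite{LQR2}, \cite{QS}, \cite{EE}). The basic tool there is that a Blaschke product of degree $n$ generates a subspace of codimension $n$; the role of such subspaces for widths goes back to S.~Fisher and C.~Micchelli \cite{FM}. This tool is lost in dimension $d\ge2$, and far less is known. F.~Bayart, Li, Queff\'elec and Rodr\'{\i}guez-Piazza \cite{BLQR} proved that $a_n(C_\phi)\ge c\,\e^{-Cn^{1/d}}$ for non-degenerate symbols. When the range is relatively compact, the exponent was related to a Monge--Amp\`ere capacity in \cite{LQR3}, by means of the solution of Kolmogorov's problem on widths, due to V.~Zakharyuta and S.~Nivoche (\cite{Zak}, \cite{Niv}; see also \cite{BN}). Particular symbols which touch the boundary are studied in \cite{BLQR} and \cite{LQR4}. The capacity results concern the scale $\e^{-cn^{1/d}}$, and Schatten criteria concern the powers of $n$. We know of no earlier two-sided estimate for a general symbol in several variables.
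\medskip

Here is the answer. To the symbol $\phi$ we attach a measure $\nu_\phi$, which on the disc has density $N_\phi(z)/(1-|z|^2)$, up to a constant, with respect to hyperbolic area. Call a pseudo-hyperbolic ball of radius $r\le1/2$ \emph{$\eps$-heavy} if its measure exceeds $(\eps/r)^2$. Let $\cM(\eps)$ be the least mass $\int(\ddb u)^d$ of a bounded plurisubharmonic function $u$ which vanishes at the boundary and is at most $\log r$ at the centre of each $\eps$-heavy ball of radius $r$. Then
\[
c\,\cM(C\eps)\le\#\{n\,;\ a_n(C_\phi)>\eps\}\le1+C\,\cM(c\,\eps),
\]
where $c$ and $C$ depend only on the space. The statement includes $d=1$, but its purpose is the case $d\ge2$.

In Section~\ref{prelim}, we define $\nu_\phi$ and prove the local estimates that we need.

In Section~\ref{main}, we prove the result (Theorems~\ref{count} and~\ref{an}). Two propositions replace Blaschke products: a plurisubharmonic function of mass $n$ yields a subspace of codimension $O(n)$, and conversely.

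In Section~\ref{examples}, we derive bounds in terms of capacities and of Luecking sets, and a formula for symbols which are analytic up to the boundary and have compact range, pluripolar or not. We also show that $\log(1/a_n)\approx n^{1/(d+1)}$ for the lens maps of the ball.
\medskip

Several ingredients are borrowed. The critical radius of Section~\ref{prelim} is modelled on the auxiliary functions of M.~Christ \cite{Chr} and Z.~Shen \cite{Shen}. Correcting a cut-off by a weighted solution of $\bar\partial$ is H\"ormander's method. The use of a potential with bounded gradient comes from H.~Donnelly and C.~Fefferman \cite{DF}. Proposition~\ref{obstacle} is an analytic counterpart of Lech's inequality between the multiplicity and the colength of an ideal \cite{Lech}.

\section{Notation}

The domain $\Omega\subset\C^d$ is either the ball $\B$ or the polydisc $\D^d$, and $|z|_\Omega$ is the norm whose unit ball is $\Omega$. The normalized volume is $V$. Let $\tau_a$ be the involutive automorphism exchanging $0$ and $a$. The pseudo-hyperbolic distance is $\varrho(a,z)=|\tau_a(z)|_\Omega$, and its open balls are denoted by $\Delta(a,r)$. We set
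\[
\psi(z)=-\log(1-|z|^2)\ \text{ on }\B,\qquad\psi(z)=-\sum_j\log(1-|z_j|^2)\ \text{ on }\D^d.
\]
The metric $\omega=\ddb\psi$ and the measure $\lambda=\omega^d$ are invariant under automorphisms. We write $|\cdot|_z$ for the length, in the metric $\omega$, of a vector or of a $(1,0)$-form at $z$. For fixed $r_0<1$, the oscillation of $\psi$ on $\Delta(a,r_0)$ is bounded, and $\lambda(\Delta(a,r))\approx r^{2d}$ for $r\le r_0$, uniformly in $a$ (see \cite{Rudin} for the ball).
\smallskip

The space $H$ is one of the following:

-- the Hardy space $H^2(\B)$, in which case we put $s=d$;

-- the Bergman space $A^2_\alpha(\Omega)$, $\alpha\ge0$, of the probability measure $V_\alpha$ proportional to $\e^{-\alpha\psi}V$, in which case $s=d+1+\alpha$ on $\B$ and $s=2+\alpha$ on $\D^d$.

\noindent For every orthonormal basis $(e_i)$ of $H$, one has $\sum|e_i|^2=\e^{s\psi}$. If $k_a$ is the normalized reproducing kernel, the operator $U_af=k_a\,(f\circ\tau_a)$ is unitary, and
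\begin{equation}\label{unitary}
|U_af|^2\e^{-s\psi}=(|f|^2\e^{-s\psi})\circ\tau_a.
\end{equation}
Unless otherwise stated, the constants $c,C>0$, and those implied by $\lesssim$ and $\approx$, depend only on $d$ and $\alpha$.
\smallskip

A \emph{symbol} is any holomorphic map $\phi\colon\Omega\to\Omega$, and $C_\phi f=f\circ\phi$. For $\eps>0$, let $\cN(\eps)\in[0,\infty]$ be the least codimension of a closed subspace of $H$ on which $\|f\circ\phi\|\le\eps\|f\|$. If $\cN(\eps)$ is finite for some $\eps$, then $C_\phi$ is bounded, because this subspace has a complement spanned by polynomials. If $C_\phi$ is bounded, the spectral theorem gives
\[
\cN(\eps)=\#\{n\ge1\,;\ a_n(C_\phi)>\eps\},
\]
where $a_n(C_\phi)$ is the distance from $C_\phi$ to the operators of rank less than $n$.
\smallskip

We abbreviate plurisubharmonic to psh. For $u$ psh and locally bounded, $\MA(u)=(\ddb u)^d$ is its Monge--Amp\`ere measure, and $m(u)$ is the total mass of this measure. Let $\cP$ be the cone of bounded psh functions on $\Omega$ which tend to $0$ at $\partial\Omega$. We shall use four standard facts (\cite{BT}, \cite{GZ}).
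\smallskip

(P1) If $u_j$ decreases to $u$, all psh and locally bounded, then $\MA(u_j)\to\MA(u)$ weakly.

(P2) If $u$ is the largest psh minorant of a bounded continuous function $\Theta$, then $\MA(u)$ is carried by $\{u=\Theta\}$.

(P3) If $u\le v$ are psh and locally bounded, then $\MA(u)\le\MA(v)$ on the set $\{u=v\}$.

(P4) For $U$ open, put $\Capa(U)=\inf\{m(u)\,;\ u\in\cP,\ u\le-1\text{ on }U\}$. On relatively compact open sets, this is the Monge--Amp\`ere capacity, which is finite and subadditive.

\section{Preliminaries}\label{prelim}

\subsection{The counting measure}

In the Bergman case, $\nu_\phi$ is the pull-back measure, normalized by the kernel:
\[
\nu_\phi(A)=\int_{\phi^{-1}(A)}\e^{s\,\psi\circ\phi}\,dV_\alpha .
\]
In the Hardy case, let $G$ be the Green function of $\B$ for the Euclidean Laplacian, with pole at $0$, normalized so that for every holomorphic $g$:
\begin{equation}\label{green}
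\|g\|^2=|g(0)|^2+\int_\B\sum_k|\partial_kg|^2\,G\,dV.
\end{equation}
We then set
\[
\nu_\phi(A)=\int_{\phi^{-1}(A)}\e^{s\,\psi\circ\phi}\sum_k|\partial_k\phi(z)|^2_{\phi(z)}\,G\,dV.
\]
For $d=1$, a change of variables shows that $d\nu_\phi$ is a constant multiple of $N_\phi(z)(1-|z|^2)^{-1}d\lambda$, where $N_\phi$ is the Nevanlinna counting function.
\smallskip

To treat both cases together, we introduce a space $X$ and a map $D\colon H\to X$. In the Bergman case, $F$ denotes a holomorphic function, $q_F=|F|^2\e^{-s\psi}$, and $Df=f$. In the Hardy case, $F=\sum F_j\,dz_j$ denotes a holomorphic $1$-form, not necessarily closed, $q_F=|F|_z^2\,\e^{-s\psi}$, and $Df=\partial f$. In both cases, $X$ consists of the $F$ for which
\[
\|F\|_X^2=\int_\Omega q_F\,d\lambda<\infty.
\]
Pulling $F$ back by $\tau_a$ and using the mean value inequality, we get
\begin{equation}\label{mean}
q_F(a)\lesssim r^{-2d}\int_{\Delta(a,r)}q_F\,d\lambda,\qquad0<r\le1/2.
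\end{equation}
In particular, $X$ is a Hilbert space.

Up to a constant factor, $q_F\,d\lambda=h(F)\,dV$, where respectively
\begin{equation}\label{h}
h(F)=\e^{-\alpha\psi}|F|^2,\qquad h(F)=\sum_j|F_j|^2-\Big|\sum_jz_jF_j\Big|^2.
\end{equation}
In the Hardy case, the usual formula for the norms of the monomials gives $\int h(\partial f)\,dV=\sum_k\frac{d^2k}{k+d}\|f_k\|^2$, where the $f_k$ are the homogeneous parts of $f$. So $D$ is bounded.

\begin{lemma}\label{AB}
For every $f\in H$ and every $a\in\Omega$:
\begin{gather}
\|f\circ\phi\|^2\le|f(\phi(0))|^2+\int_\Omega q_{Df}\,d\nu_\phi,\label{A}\\
\int_{\Delta(a,1/2)}|f|^2\e^{-s\psi}\,d\nu_\phi\lesssim\|f\circ\phi\|^2.\label{B}
\end{gather}
In particular, $\nu_\phi$ is locally finite.
\end{lemma}

\noindent{\bf Proof.} In the Bergman case, $\|f\circ\phi\|^2=\int|f|^2\e^{-s\psi}d\nu_\phi$, and both inequalities are clear.

In the Hardy case, \eqref{A} follows from \eqref{green} and the chain rule. For \eqref{B}, put $g=f\circ\phi$ and $(b_1,\dots,b_d)=\tau_a\circ\phi$. We have $g\,\partial_kb_j=\partial_k(b_jg)-b_j\partial_kg$ and $\sum|b_j|^2<1$. Hence \eqref{green} gives
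\[
\int_\B|g|^2\sum_{j,k}|\partial_kb_j|^2\,G\,dV\le2\sum_j\|b_jg\|^2+2\|g\|^2\le4\|g\|^2.
\]
Where $\phi(z)\in\Delta(a,1/2)$, the invariance of $\omega$ shows that $|\partial_k\phi|^2_{\phi(z)}\lesssim\sum_j|\partial_kb_j|^2$. This proves \eqref{B}. The last assertion is the case $f=1$. \qed

\subsection{The critical radius}

We say that $\Delta(z,r)$ is \emph{$\eps$-heavy} if $r\le1/2$ and $r^2\nu_\phi(\Delta(z,r))>\eps^2$. The \emph{critical radius} is
\[
r_\eps(z)=\inf\{r\,;\ \Delta(z,r)\text{ is $\eps$-heavy}\},
\]
with $r_\eps(z)=1$ if there is no such $r$. It increases with $\eps$. As a function of $z$, it is upper semicontinuous, since the balls are open, and it is bounded away from $0$ on compact sets, since $\nu_\phi$ is locally finite.

\begin{lemma}\label{domination}
For every $F\in X$:
\[
\int_\Omega q_F\,d\nu_\phi\lesssim\eps^2\int_\Omega q_F\,r_\eps^{-2d-2}\,d\lambda.
\]
\end{lemma}

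\noindent{\bf Proof.} Put $\rho=\min(r_\eps,1/2)$. If $\Delta(a,r)$ is heavy, so is $\Delta(z,r+\varrho(a,z))$, provided that its radius is at most $1/2$. Hence $|\rho(z)-\rho(a)|\le\varrho(a,z)$. It follows that if $z\in\Delta(a,\rho(a)/4)$, then $\rho(z)\approx\rho(a)$ and $a\in\Delta(z,\rho(z)/3)$.

Apply \eqref{mean} with $r=\rho(a)/4$ and integrate in $a$. By Fubini's theorem:
\[
\int q_F\,d\nu_\phi\lesssim\int q_F(z)\,\rho(z)^{-2d}\,\nu_\phi\big(\Delta(z,\rho(z)/3)\big)\,d\lambda(z).
\]
The ball $\Delta(z,\rho(z)/3)$ is not heavy, so its measure is at most $9\eps^2/\rho(z)^2$. Since $\rho\ge r_\eps/2$, the lemma follows. \qed

\subsection{Monge--Amp\`ere mass and invariant volume}

\begin{lemma}\label{volume}
For every $u\in\cP$ and $t>0$, one has $\lambda(\{u<-t\})\lesssim t^{-d}\,m(u)$.
\end{lemma}

\noindent{\bf Proof.} A direct computation gives $i\partial\psi\wedge\bar\partial\psi\le C\omega$. Let $T$ be a smooth closed positive $(d-1,d-1)$-form, and let $\gamma$ be a smooth real function with compact support. By Stokes' formula,
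\[
\int\gamma^2\,\omega\wedge T=-2\int\gamma\,i\partial\gamma\wedge\bar\partial\psi\wedge T,
\]
and the Cauchy--Schwarz inequality yields
\begin{equation}\label{hardy}
\int\gamma^2\,\omega\wedge T\lesssim\int i\partial\gamma\wedge\bar\partial\gamma\wedge T.
\end{equation}

Suppose first that $v$ is smooth and psh on an open subset of $\Omega$ in which $\{v<-t\}$ is relatively compact. Put
\[
I_k(t)=\int_{\{v<-t\}}(\ddb v)^k\wedge\omega^{d-k}.
\]
Choose $\chi$ smooth, equal to $1$ on $(-\infty,-2t]$ and to $0$ on $[-t,\infty)$, with $|\chi'|\le2/t$. The function $\tilde\chi(x)=\int_x^0\chi'^2$ is at most $4/t$ and vanishes on $[-t,\infty)$. With $T=(\ddb v)^k\wedge\omega^{d-1-k}$ and $\gamma=\chi(v)$, inequality \eqref{hardy} and Stokes' formula give
\[
I_k(2t)\lesssim\int\chi'(v)^2\,i\partial v\wedge\bar\partial v\wedge T=\int\tilde\chi(v)\,\ddb v\wedge T\le\frac4t\,I_{k+1}(t).
\]
By iteration, $I_0(2^dt)\lesssim t^{-d}I_d(t)$.

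Now let $u\in\cP$. The closure $K$ of $\{u<-t\}$ is compact in $\Omega$. The regularizations $u_j$ of $u$ by convolution decrease to $u$, so $\{u_j<-t\}\subset K$, and
\[
\lambda(\{u_j<-2^dt\})\lesssim t^{-d}\MA(u_j)(K).
\]
We let $j\to\infty$, use (P1), and replace $t$ by $2^{-d}t$. \qed

\subsection{The $\bar\partial$-equation}

Let $h$ be a smooth Hermitian metric on a trivial bundle, with Chern connection $\nabla$ and curvature $R_{j\bar k}$. Recall that $h$ is \emph{Nakano semipositive} if $\sum_{j,k}h(R_{j\bar k}\xi^j,\xi^k)\ge0$ for all vectors $\xi^1,\dots,\xi^d$ of the fibre. We need the following case of the $L^2$ existence theorem.

\begin{theorem}[H\"ormander, Demailly; \cite{Dem}, Th\'eor\`eme 4.1]\label{dbar}
Let $U\subset\C^d$ be a bounded convex domain. Near $\overline U$, let $h$ be Nakano semipositive, let $w$ be smooth and strictly psh, let $F$ be a holomorphic section, and let $\gamma$ be a smooth function. Then there is a section $S$ on $U$ with $\bar\partial S=F\,\bar\partial\gamma$ and
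\[
\int_Uh(S)\,\e^{-w}\,dV\le\int_U|\bar\partial\gamma|_w^2\,h(F)\,\e^{-w}\,dV,
\]
where $|\cdot|_w$ is the length in the metric $\ddb w$.
\end{theorem}

Both metrics in \eqref{h} are Nakano semipositive. For the first one, this means that $\alpha\psi$ is psh. For the second one, regard the $\xi^j$ as constant sections in the general identity
\[
\sum_{j,k}h(R_{j\bar k}\xi^j,\xi^k)=h\Big(\sum_j\nabla_j\xi^j\Big)-\sum_{j,k}\partial_j\bar\partial_k\,h(\xi^j,\xi^k).
\]
The last sum equals $-|\sum_j\xi^j_j|^2$, so the right-hand side is non-negative.

\section{Approximation numbers and Monge--Amp\`ere mass}\label{main}

For a symbol $\phi$ and $\eps>0$, we set
\begin{align*}
\cM(\eps)&=\inf\{m(u)\,;\ u\in\cP,\ u\le\log r_\eps\},\\
\cV(\eps)&=\inf\big\{\lambda(\{(2d+2)\,u<-1\})\,;\ u\text{ psh},\ u\le\log r_\eps\big\},
\end{align*}
with $\inf\emptyset=\infty$.

\begin{theorem}\label{count}
There is a constant $C$, depending only on $H$, such that for every symbol $\phi$ and every $\eps>0$:
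\[
\cN(C\eps)\le1+C\,\cV(\eps),\qquad\cV(\eps)\le C\,\cM(\eps),\qquad\cM(C\eps)\le C\,\cN(\eps).
\]
\end{theorem}

Since $a_n(C_\phi)\le\eps$ if and only if $\cN(\eps)<n$, it follows that:

\begin{theorem}\label{an}
Let $C_\phi$ be bounded on $H$, and put $b(x)=\inf\{\eps>0\,;\ \cM(\eps)\le x\}$. Then, with constants depending only on $H$:
\[
c\,b(Cn)\le a_n(C_\phi)\le C\,b(cn),\qquad n\ge2.
\]
\end{theorem}

Theorem~\ref{count} rests on two propositions, in which the symbol does not appear. We state them now and prove them afterwards.

\begin{proposition}\label{subspace}
Let $u\le0$ be psh on $\Omega$, with $\Lambda=\lambda(\{u<-1\})<\infty$. There is a closed subspace $Y$ of $X$, of codimension at most $C\Lambda$, such that
\[
\int_\Omega q_F\,\e^{-u}\,d\lambda\le C\,\|F\|_X^2,\qquad F\in Y.
\]
\end{proposition}

For a closed subspace $W$ of $H$, put
\[
\kappa_W(z)=\e^{-s\psi(z)}\sup\{|f(z)|^2\,;\ f\in W,\ \|f\|\le1\}\in[0,1].
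\]

\begin{proposition}\label{obstacle}
Let $W$ have codimension $n<\infty$. Put $E=\{\kappa_W\le1/2\}$ and $E'=\bigcup_{a\in E}\Delta(a,1/2)$. Then $E'$ is relatively compact in $\Omega$, and for every $0<\eta\le1$ there is $u\in\cP$ such that
\[
m(u)\le Cn\qquad\text{and}\qquad u\le\log(\kappa_W+\eta)-2\ \text{ on }E'.
\]
\end{proposition}

\noindent{\bf Proof of Theorem~\ref{count}.} 1) Let $u\le\log r_\eps$ be psh, with $\Lambda=\lambda(\{(2d+2)u<-1\})$ finite. Apply Proposition~\ref{subspace} to $(2d+2)u$. The functions $f\in H$ with $Df\in Y$ and $f(\phi(0))=0$ form a closed subspace of codimension at most $1+C\Lambda$. For such $f$, inequality \eqref{A} and Lemma~\ref{domination} give
\[
\|f\circ\phi\|^2\lesssim\eps^2\int q_{Df}\,\e^{-(2d+2)u}\,d\lambda\lesssim\eps^2\|Df\|_X^2\lesssim\eps^2\|f\|^2.
\]
This is the first inequality.
\smallskip

2) The second inequality follows from Lemma~\ref{volume}.
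\smallskip

3) Let $n=\cN(\eps)$ be finite, and let $W$ be a closed subspace of codimension $n$ on which $\|f\circ\phi\|\le\eps\|f\|$. We claim that, for some $C_1\ge2$:
\begin{equation}\label{kappa}
\kappa_W\le C_1\,r_\eps^2.
\end{equation}
Indeed, let $\Delta(a,r)$ be $\eps$-heavy, and let $f\in W$ with $\|f\|\le1$. On $\Delta(a,3/4)$, we have $|f|\lesssim\e^{s\psi(a)/2}$. The Schwarz lemma, applied to $f\circ\tau_a$, gives
\[
|f(a)|^2\e^{-s\psi(a)}\lesssim|f(z)|^2\e^{-s\psi(z)}+r^2,\qquad z\in\Delta(a,r).
\]
Averaging in $z$ with respect to $\nu_\phi$, and using \eqref{B}, we get
\[
|f(a)|^2\e^{-s\psi(a)}\lesssim\frac{\eps^2}{\nu_\phi(\Delta(a,r))}+r^2\le2r^2.
\]
This proves \eqref{kappa}, which is trivial where $r_\eps=1$.

Put $\delta=(2C_1)^{-1/2}$. Each ball $\Delta(a,1/2)$ is covered by a fixed number $p$ of balls of radius $\delta$ whose centres lie in it. Let $A=\sqrt p/\delta$. If $r_{A\eps}(a)<1$, then $\nu_\phi(\Delta(a,1/2))>A^2\eps^2$, so one of these $p$ balls is $\eps$-heavy. By \eqref{kappa}, its centre belongs to the set $E$ of Proposition~\ref{obstacle}. Thus $r_{A\eps}=1$ outside $E'$.

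Since $E'$ is relatively compact, $\eta=\inf r_{A\eps}^2$ is positive. Let $u$ be given by Proposition~\ref{obstacle} for this $\eta$, and put $C_2=\log(C_1+1)$. On $E'$, we have $u\le-1$. We also have $u\le2\log r_{A\eps}+C_2$ there, by \eqref{kappa} and because $r_\eps\le r_{A\eps}$. Hence $(1+C_2)u\le\log r_{A\eps}$ on $E'$, and so on all of $\Omega$. Therefore $\cM(A\eps)\le(1+C_2)^d\,m(u)\lesssim n$. \qed

\noindent{\bf Proof of Proposition~\ref{subspace}.} Put $E=\{u<-1\}$. Let $X_u$ be the Hilbert space of the $F\in X$ with $\|F\|_u^2=\int q_F\,\e^{-u}d\lambda<\infty$.
\smallskip

\emph{Approximation.} We show that for each $F\in X$ there is $\tilde F\in X_u$ such that
\begin{equation}\label{approx}
\|F-\tilde F\|_X^2\le C_0\int_Eq_F\,d\lambda,\qquad\|\tilde F\|_u^2\le C_0\|F\|_X^2.
\end{equation}
Let $\Omega_j=(1-1/j)\Omega$. By convolution, we get smooth psh functions $u_j\le0$, defined near $\overline{\Omega_j}$, which decrease to $u$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. We apply Theorem~\ref{dbar} on $\Omega_j$, with
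\[
\gamma=\chi(u_j),\qquad w=u_j+\e^{u_j}+|z|^2.
\]
The difference $w-u_j$ is bounded, and $\ddb w\ge\e^{u_j}\,i\partial u_j\wedge\bar\partial u_j$. Hence $|\bar\partial\gamma|_w^2\,\e^{-w}$ is bounded by a constant. It vanishes outside $\{-2<u_j<-1\}$, and $\{u_j<-1\}\subset E$. The solution $S_j$ therefore satisfies
\[
\int_{\Omega_j}h(S_j)\,\e^{-u_j}\,dV\lesssim\int_Eh(F)\,dV.
\]
The section $\tilde F_j=\chi(u_j)F-S_j$ is holomorphic on $\Omega_j$. Since $\e^{-u_j}\ge1$ and $\chi(u_j)^2\e^{-u_j}\le\e^2$, we get
\[
\int_{\Omega_j}q_{F-\tilde F_j}\,d\lambda\lesssim\int_Eq_F\,d\lambda,\qquad\int_{\Omega_j}q_{\tilde F_j}\,\e^{-u_j}\,d\lambda\lesssim\|F\|_X^2.
\]
By \eqref{mean}, a subsequence of $(\tilde F_j)$ converges uniformly on compact sets. By Fatou's lemma, its limit satisfies \eqref{approx}.
\smallskip

\emph{Counting dimensions.} Let $T$ be the positive operator on $X$ defined by $\langle TF,F\rangle=\int_Eq_F\,d\lambda$. Evaluation at a point has rank at most $d$, so \eqref{mean} shows that $\sum_iq_{F^i}\lesssim1$ for every orthonormal basis $(F^i)$ of $X$. Hence $\operatorname{tr}T\lesssim\Lambda$. The spectral subspace $Z$ of $T$ for $[0,1/(4C_0)]$ thus has codimension $\lesssim\Lambda$.

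Let $J\colon X_u\to X$ be the inclusion. For $F\in Z$, \eqref{approx} gives $\|F-\tilde F\|_X\le\frac12\|F\|_X$, so that
\[
\tfrac12\|F\|_X^2\le|\langle F,J\tilde F\rangle|\le\|J^*F\|_u\,\sqrt{C_0}\,\|F\|_X.
\]
This means that $\langle JJ^*F,F\rangle\ge c_0\|F\|_X^2$ on $Z$, with $c_0=1/(4C_0)$. The spectral subspace of $JJ^*$ for $[0,c_0)$ therefore meets $Z$ only at $0$, and has dimension $\lesssim\Lambda$. Let $Y$ be its orthogonal complement. Every $F\in Y$ can be written $F=JJ^*F'$ with $\|F'\|_X\le\|F\|_X/c_0$. Then $F\in X_u$, and $\|F\|_u^2=\langle F,F'\rangle\le\|F\|_X^2/c_0$. \qed

\noindent{\bf Proof of Proposition~\ref{obstacle}.} If $E$ is empty, take $u=0$. Otherwise, let $(e_i)$ be an orthonormal basis of $H$ whose first $n$ vectors span $W^\perp$. Then
\[
B:=1-\kappa_W=\e^{-s\psi}\sum_{i\le n}|e_i|^2.
\]

\emph{Size of $E$.} We first show that
\begin{equation}\label{weak}
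\lambda(\{B\ge1/4\})\lesssim n.
\end{equation}
In the Bergman case, $\int B\,d\lambda$ is a constant multiple of $n$. In the Hardy case, put $M(\zeta)=\sum_{i\le n}\sup_{t<1}|e_i(t\zeta)|^2$ on the sphere, whose normalized measure is $\sigma$. The radial maximal theorem gives $\int M\,d\sigma\lesssim n$. In polar coordinates,
\[
\lambda(\{B\ge1/4\})\lesssim\int\!\!\int_{\{(1-t^2)^{-d}\le4M(\zeta)\}}\frac{t\,dt}{(1-t^2)^{d+1}}\,d\sigma(\zeta)\lesssim\int M\,d\sigma,
\]
and \eqref{weak} follows.

By \eqref{unitary}, $B\circ\tau_a=\e^{-s\psi}\sum_{i\le n}|U_ae_i|^2$. The holomorphic vector $(U_ae_i)_{i\le n}$ has length at most $\e^{s\psi/2}$. By Cauchy's estimates, the derivatives of order at most $2$ of $B\circ\tau_a$ are bounded on $\frac12\Omega$, uniformly in $a$ and $W$. So there is a constant $\delta_0\le1/16$ such that $B\ge1/4$ on $\Delta(a,\delta_0)$ whenever $a\in E$.

Take a maximal family of points $\xi_j\in E$ for which the balls $\Delta(\xi_j,\delta_0)$ are disjoint. By \eqref{weak}, there are at most $Cn$ of them. By maximality, $E'\subset\bigcup_j\Delta(\xi_j,5/8)$. In particular, $E'$ is relatively compact.
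\smallskip

\emph{A smooth obstacle.} Fix a smooth $\beta_0$ with values in $[0,1]$, equal to $1$ on $\frac58\Omega$ and supported in $\frac34\Omega$. Put
\[
\beta=1-\prod_j(1-\beta_0\circ\tau_{\xi_j}),\qquad\Theta=\beta\,\big(\log(\kappa_W+\eta)-2\big).
\]
Then $\beta=1$ on $E'$, and $\Theta\le0$ is smooth. Its support $K$ is compact, and $\lambda(K)\lesssim n$. We claim that
\begin{equation}\label{quasi}
\ddb\Theta\ge-C_3\,\omega,
\end{equation}
with $C_3$ independent of $\eta$ and $W$. On $E'$, this holds because
\[
\log(\kappa_W+\eta)+s\psi=\log\Big(\sum_{i>n}|e_i|^2+\eta\sum_i|e_i|^2\Big)
\]
is psh. Let now $a\notin E$. Only a bounded number of the $\xi_j$ lie in $\Delta(a,3/4)$, so the derivatives of order at most $2$ of $\beta\circ\tau_a$ at $0$ are bounded. The same is true for $\log(\kappa_W+\eta)\circ\tau_a$, since $1/2\le\kappa_W(a)+\eta\le2$. Hence \eqref{quasi} holds at $a$.
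\smallskip

\emph{Its envelope.} Let $u$ be the largest psh minorant of $\Theta$. A large multiple of $\max(\log|z|_\Omega,-1)$ lies below $\Theta$, so $u\in\cP$. The required bound on $E'$ is $u\le\Theta$. By the maximum principle, $u<0$ everywhere, so $\{u=\Theta\}\subset K$.

The function $\Theta+C_3\psi$ is psh by \eqref{quasi}, and it dominates $u+C_3\psi$. By (P3), on the set $\{u=\Theta\}$:
\[
\MA(u)\le\MA(u+C_3\psi)\le(\ddb\Theta+C_3\omega)^d.
\]
The form $(\ddb\Theta+C_3\omega)^d-(C_3\omega)^d$ is the differential of a form supported in $K$. Hence (P2) and Stokes' formula give
\[
m(u)\le\int_K(\ddb\Theta+C_3\omega)^d=C_3^d\,\lambda(K)\lesssim n.
\]
This ends the proof. \qed

\noindent{\bf Remark 1.} When $\cM(\eps)$ is finite, both infima are attained by one function, the largest psh minorant of $\log r_\eps$. Indeed, this minorant belongs to $\cP$, and $m$ is decreasing on $\cP$ by the comparison principle.
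\medskip

\noindent{\bf Remark 2.} The symbol was used only through Lemma~\ref{AB}. Thus Theorem~\ref{count} holds for the embedding of $A^2_\alpha(\Omega)$ in $L^2(\mu)$, for every locally finite positive measure $\mu$, with $\e^{s\psi}\mu$ in place of $\nu_\phi$. This covers all positive Toeplitz operators and all weighted composition operators on these spaces.
\medskip

\noindent{\bf Remark 3.} Balls of small radius are needed in the obstacle. For $d=2$ and $L=\log(1/\eps)$, the symbols $(z_1/2,0)$ and $(z_1/2,z_2/2)$ give diagonal operators, with $\cN(\eps)\approx L$ and $\cN(\eps)\approx L^2$ respectively. Both measures $\nu_\phi$ have compact support, and they are essentially alike on balls of fixed size.

\section{Explicit estimates and examples}\label{examples}

\subsection{Capacities and Luecking sets}

For $j\ge0$, consider the open sets $E_j(\eps)=\{r_\eps<2^{1-2^j}\}$. Each point of $E_j(\eps)$ is the centre of an $\eps$-heavy ball of radius at most $2^{-2^{j-1}}$.

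\begin{corollary}\label{capacities}
For every symbol $\phi$:
\[
c\,\sup_j2^{jd}\Capa\big(E_j(C\eps)\big)\le\cN(\eps)\le1+C\sum_j2^{jd}\Capa\big(E_j(c\eps)\big).
\]
\end{corollary}

If $C_\phi$ is bounded, \eqref{B} with $f=k_a$ gives $r_\eps\gtrsim\min(1,\eps/\|C_\phi\|)$. The sum then has only $O(\log\log(1/\eps))$ non-zero terms as $\eps\to0$.
\medskip

\noindent{\bf Proof.} Write $E_j=E_j(\eps)$. If $u\le\log r_\eps$, then $u\le-2^{j-1}\log2$ on $E_j$. So $\cM(\eps)\gtrsim2^{jd}\Capa(E_j)$, which gives the lower bound.

For the upper bound, we may assume that the sum is finite. For each non-empty $E_j$, choose $u_j\in\cP$ with $u_j\le-1$ on $E_j$ and $m(u_j)\le2\Capa(E_j)$. Put $w_j=(4d+5)2^ju_j$. On $E_j\setminus E_{j+1}$, we have $r_\eps^{-2d-2}\le\e^{(4d+4)2^j}$. Hence, everywhere,
\[
r_\eps^{-2d-2}\le1+\sum_j\e^{-2^j}\e^{-w_j}.
\]
By Lemma~\ref{volume}, the subspace $Y_j$ attached to $w_j$ by Proposition~\ref{subspace} has codimension $\lesssim2^{jd}\Capa(E_j)$. On $Y=\bigcap Y_j$, we get $\int q_F\,r_\eps^{-2d-2}d\lambda\lesssim\|F\|_X^2$. We conclude as in part 1) of the proof of Theorem~\ref{count}. \qed

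Take a maximal $1/4$-separated sequence $(\xi_k)$ in $\Omega$, and a Borel partition $(R_k)$ of $\Omega$ with $\Delta(\xi_k,1/8)\subset R_k\subset\Delta(\xi_k,1/4)$. These sets play the role of the Luecking sets.

\begin{corollary}\label{cells}
For every symbol $\phi$:
\[
c\,\#\{k\,;\ \nu_\phi(R_k)>C\eps^2\}\le\cN(\eps)\le1+C\sum_k\Big(\log^+\frac{C\,\nu_\phi(R_k)}{\eps^2}\Big)^d.
\]
\end{corollary}

\noindent{\bf Proof.} If $\nu_\phi(R_k)>4\eps^2$, then $r_\eps\le1/2$ on $R_k$. The number of such $k$ is therefore $\lesssim\cV(\eps)$, and the lower bound follows from Theorem~\ref{count}.

A ball of radius at most $1/2$ meets a bounded number of the $R_k$. Hence $E_j(\eps)$ is covered by the balls $\Delta(\xi_k,3/4)$ for which $C\nu_\phi(R_k)>2^{2^j}\eps^2$. These balls all have the same capacity. We apply (P4) and Corollary~\ref{capacities}, and sum first over $j$. \qed

Integrating against $\eps^{p-1}d\eps$, we find that $C_\phi\in S_p$ if and only if $\sum_k\nu_\phi(R_k)^{p/2}<\infty$, for every $p>0$. On the disc, these are the criteria of \cite{Lue} and \cite{LZ}.

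\subsection{Symbols with compact range}

From now on, $L=\log(1/\eps)$, the number $\eps$ is small, and the constants may depend on the symbol.

\begin{theorem}\label{compact}
Let $\phi$ be non-constant and holomorphic near $\overline\Omega$, with $K=\phi(\overline\Omega)\subset\Omega$. Put $K_\eps=\{z\,;\ \varrho(z,K)<\eps\}$. Then
\[
\cN(\eps)\approx L^d\,\Capa(K_\eps).
\]
\end{theorem}

If the Jacobian of $\phi$ is not identically zero, then $\Capa(K_\eps)\approx1$, and we recover the rate $\e^{-cn^{1/d}}$ of \cite{BLQR}. Otherwise $K$ is pluripolar, and its capacity does not determine the rate. The theorem shows that the capacities of its neighbourhoods do.
\medskip

\noindent{\bf Proof.} \emph{Upper bound.} The measure $\nu_\phi$ is finite and carried by $K$, so $r_{C\eps}\ge\max(\varrho(\cdot,K),\eps)$ for a suitable $C$. Let $u\in\cP$ with $u\le-1$ on $K_\eps$, and let $x\in K$. Then $Lu\circ\tau_x\le\log\eps$ on $\eps\Omega$. The maximum principle on the complex lines through $0$ gives $Lu\circ\tau_x\le\log\max(|z|_\Omega,\eps)$. Hence $Lu\le\log r_{C\eps}$, and $\cM(C\eps)\le L^d\Capa(K_\eps)$. Since $Lu\le-\log2$ on $\Delta(x,1/2)$, Lemma~\ref{volume} also shows that $L^d\Capa(K_\eps)\gtrsim1$. The upper bound follows from Theorem~\ref{count}, because $K_\eps$ increases with $\eps$.
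\smallskip

\emph{Lower bound.} There is $A>0$ such that
\begin{equation}\label{loj}
\nu_\phi(\Delta(x,\delta))\gtrsim\delta^A,\qquad x\in K,\ 0<\delta\le1/4.
\end{equation}
Indeed, $\phi$ is Lipschitz, so $\phi^{-1}(\Delta(x,\delta))$ contains a Euclidean ball $Q$ of radius $c\delta$, at distance at least $c\delta$ from $\partial\Omega$. This suffices in the Bergman case. In the Hardy case, $G\gtrsim\delta$ on $Q$. Moreover, by compactness, there is $l$ such that at each point of $\overline\Omega$ some derivative of $\phi$ of order between $1$ and $l$ has modulus at least $c$. Cauchy's estimates then give $\int_Q\sum_k|\partial_k\phi|^2dV\gtrsim\delta^{2d+2l}$, and \eqref{loj} follows.

Take $\delta=\eps^{1/(A+2)}$. By \eqref{loj}, for any fixed $C$ and for small $\eps$, the ball $\Delta(z,2\delta)$ is $C\eps$-heavy for every $z\in K_\delta$. Thus $\log r_{C\eps}\le-cL$ on $K_\delta\supset K_\eps$, and $\cM(C\eps)\gtrsim L^d\Capa(K_\eps)$. \qed

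\subsection{Lens maps of the ball}

The map $(\zeta,\zeta')\mapsto(\tanh\zeta,\ \zeta'/\cosh\zeta)$ identifies $\B$ with the domain
\[
\{(\zeta,\zeta')\in\C\times\C^{d-1}\,;\ |{\rm Im}\,\zeta|<\pi/4,\ |\zeta'|^2<\cos(2\,{\rm Im}\,\zeta)\},
\]
on which the real translations of $\zeta$ are automorphisms. For $0<\theta,\theta'<1$, the \emph{lens map} is the symbol given in these coordinates by
\[
\phi(\zeta,\zeta')=(\theta\zeta,\theta'\zeta').
\]
Its range touches the sphere at $(\pm1,0)$. For $d=1$, it is the usual lens map, for which $\log(1/a_n)\approx\sqrt n$ on $H^2$ (\cite{LQR1}, \cite{Lens}).

\begin{theorem}\label{lens}
On $H^2(\B)$ and on $A^2_\alpha(\B)$, the lens maps induce compact operators, and as $n\to\infty$:
\[
\log\frac1{a_n(C_\phi)}\approx n^{1/(d+1)}.
\]
\end{theorem}

\noindent{\bf Proof.} We have to show that $\cN(\eps)\approx L^{d+1}$.
\smallskip

\emph{Upper bound.} The range of $\phi$ is relatively compact modulo real translations. So there is $r_0<1$ such that each $R_k$ which meets it lies in a ball $\Delta((t,0),r_0)$, with $t=\tanh x$ real. There are boundedly many such $R_k$ for each unit interval of values of $x$. By symmetry, let $t\ge0$.

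Fix an integer $M$ with $2M\theta>s$, and put $f(z)=(1-t)^{M-s/2}(1-tz_1)^{-M}$. Then $|f|^2\e^{-s\psi}\approx1$ on $R_k$. The first coordinate of $\phi$ satisfies $|1-\phi_1(z)|\gtrsim|1-z_1|^\theta$, so that
\[
|1-t\phi_1(z)|\gtrsim(1-t)+|1-z_1|^\theta.
\]
The set $\{|1-z_1|<y\}$ has measure $O(y^s)$, for $\sigma$ or for $V_\alpha$ according to the case. Hence \eqref{B} gives
\[
\nu_\phi(R_k)\lesssim\|f\circ\phi\|^2\lesssim(1-t)^{s/\theta-s}\lesssim\e^{-c|x|}.
\]
In the upper bound of Corollary~\ref{cells}, there are thus $O(L)$ non-zero terms, each of size $O(L^d)$.
\smallskip

\emph{Lower bound.} Let $T_\delta=\{|{\rm Im}\,\zeta|<\delta,\ |\zeta'|<\delta\}$, and fix $\delta$ so small that $T_{2\delta}\subset\phi(T_{1/4})$. On $T_{1/4}$, by translation invariance, $\omega$ and $\lambda$ are comparable to the Euclidean metric and volume in the coordinates $(\zeta,\zeta')$. So $\phi$ distorts them there by bounded factors, and in particular $|\partial_k\phi|_{\phi(z)}\gtrsim1$. We also have $1-|z|^2\approx\e^{-2|{\rm Re}\,\zeta|}$ on $T_{1/4}$, and $G\gtrsim1-|z|$. By the definition of $\nu_\phi$, for some $A>0$:
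\[
d\nu_\phi\gtrsim\e^{-A|{\rm Re}\,\zeta|}\,d\lambda\quad\text{on }T_{2\delta}.
\]

Put $r=\eps^{1/(4d+4)}$. For $z\in T_\delta$ with $|{\rm Re}\,\zeta|\le L/A$, we get $r^2\nu_\phi(\Delta(z,r))\gtrsim\eps^{3/2}$, so $\Delta(z,r)$ is $\eps$-heavy. Hence $\log r_\eps\le-L/(4d+4)$ on a set of invariant volume $\gtrsim L$. By Lemma~\ref{volume}, $\cM(\eps)\gtrsim L^{d+1}$, and Theorem~\ref{count} ends the proof. \qed

\section{Questions}

We close with three problems that the method leaves open.
\smallskip

{\bf 1.} Theorem~\ref{an} loses a constant factor in the index. For regular compact sets, the solution of Kolmogorov's problem gives the exact constant. For which symbols touching the boundary is $\cN(\eps)$ asymptotic to the Monge--Amp\`ere mass of a suitable envelope?
\smallskip

{\bf 2.} Is there an analogue of Theorem~\ref{count} for $H^2(\D^d)$? Our proof needs an estimate such as \eqref{A}, which we do not have there, and Carleson measures for this space are much more delicate (see \cite{CD}).
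\smallskip

{\bf 3.} Does a similar obstacle problem govern the approximation numbers on $H^p(\B)$, $p\ne2$? Proposition~\ref{subspace} relies on $L^2$ estimates.

\begin{thebibliography}{99}
\footnotesize

\bibitem{BN} O. Bandtlow and S. Nivoche, New solution of a problem of Kolmogorov on width asymptotics in holomorphic function spaces, J. Eur. Math. Soc. 24 (2022).

\bibitem{BLQR} F. Bayart, D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, Approximation numbers of composition operators on the Hardy and Bergman spaces of the ball and of the polydisk, Math. Proc. Cambridge Philos. Soc. 165 (2018).

\bibitem{BT} E. Bedford and B. A. Taylor, A new capacity for plurisubharmonic functions, Acta Math. 149 (1982).

\bibitem{CD} N. Chalmoukis and A. Dayan, Simply interpolating and Carleson sequences for Hardy spaces in the polydisc, arXiv:2412.09099.

\bibitem{Chr} M. Christ, On the $\bar\partial$ equation in weighted $L^2$ norms in $\C^1$, J. Geom. Anal. 1 (1991).

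\bibitem{Dem} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem{DF} H. Donnelly and C. Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, Ann. of Math. 118 (1983).

\bibitem{EE} O. El-Fallah and M. El Ibbaoui, Trace estimates of Toeplitz operators on Bergman spaces and applications to composition operators, Rev. Mat. Iberoam. 38 (2022).

\bibitem{FM} S. Fisher and C. Micchelli, The $n$-width of sets of analytic functions, Duke Math. J. 47 (1980).

\bibitem{GZ} V. Guedj and A. Zeriahi, Degenerate complex Monge--Amp\`ere equations, EMS Tracts in Mathematics 26, 2017.

\bibitem{Lech} C. Lech, Note on multiplicities of ideals, Ark. Mat. 4 (1960).

\bibitem{LLQR} P. Lef\`evre, D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, Some examples of compact composition operators on $H^2$, J. Funct. Anal. 255 (2008); arXiv:0806.4203.

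\bibitem{Lens} P. Lef\`evre, D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, Some new properties of composition operators associated with lens maps, Israel J. Math. 195 (2013); arXiv:1201.0636.

\bibitem{LQR1} D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, On approximation numbers of composition operators, J. Approx. Theory 164 (2012).

\bibitem{LQR2} D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, A spectral radius type formula for approximation numbers of composition operators, J. Funct. Anal. 267 (2014).

\bibitem{LQR3} D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, Pluricapacity and approximation numbers of composition operators, J. Math. Anal. Appl. 474 (2019).

\bibitem{LQR4} D. Li, H. Queff\'elec and L. Rodr\'{\i}guez-Piazza, Some examples of composition operators and their approximation numbers on the Hardy space of the bi-disk, arXiv:1706.03570.

\bibitem{Lue} D. Luecking, Trace ideal criteria for Toeplitz operators, J. Funct. Anal. 73 (1987).

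\bibitem{LZ} D. Luecking and K. Zhu, Composition operators belonging to the Schatten ideals, Amer. J. Math. 114 (1992).

\bibitem{Niv} S. Nivoche, Proof of a conjecture of Zahariuta concerning a problem of Kolmogorov on the $\eps$-entropy, Invent. Math. 158 (2004).

\bibitem{QS} H. Queff\'elec and K. Seip, Decay rates for approximation numbers of composition operators, J. Anal. Math. 125 (2015); arXiv:1302.4116.

\bibitem{Rudin} W. Rudin, Function theory in the unit ball of $\C^n$, Springer, 1980.

\bibitem{Sh} J. Shapiro, The essential norm of a composition operator, Ann. of Math. 125 (1987).

\bibitem{Shen} Z. Shen, $L^p$ estimates for Schr\"odinger operators with certain potentials, Ann. Inst. Fourier 45 (1995).

\bibitem{Zak} V. Zakharyuta, Kolmogorov problem on widths asymptotics and pluripotential theory, Contemp. Math. 481 (2009).

\end{thebibliography}

\end{document}
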